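# The List Edge Colouring Conjecture up to a polylogarithmic error

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simple graph with $n$ vertices and maximum degree $\Delta$ has list chromatic index at most $\Delta+O(\log^2\Delta+\log n)$. The best previous general bound, due to Molloy and Reed (2000), was $\Delta+O(\sqrt\Delta\log^4\Delta)$. As a consequence, the List Edge Colouring Conjecture holds exactly for almost all graphs. We also prove Zhu's conjecture on edge $\lambda$-choosability up to an additive error $O(\log^2\Delta)$.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. Write $\chi'(G)$ for the chromatic index and $\mathrm{ch}'(G)$ for the list chromatic index. The List Edge Colouring Conjecture asserts that $\mathrm{ch}'(G)=\chi'(G)$. By Vizing's theorem it would give $\mathrm{ch}'(G)\le\Delta+1$.

**Previous results.** The conjecture is known for special classes. These include bipartite graphs (Galvin [6]), complete graphs of odd order (Häggkvist and Janssen [7]), and $K_{p+1}$, $K_{p-1}$ and $K_{2p}$ for odd primes $p$ (Schauz, Jafari; see [8]). For general graphs, the successive bounds on $\mathrm{ch}'(G)-\Delta$ are:

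- $o(\Delta)$, by Kahn [9] in 1996;
- $O(\Delta^{2/3}\sqrt{\log\Delta})$, by Häggkvist and Janssen [7] in 1997;
- $O(\sqrt\Delta\log^4\Delta)$, by Molloy and Reed [13] in 2000.

To my knowledge the last bound has not been improved (see [12]), even for graphs with $\Delta$ linear in $n$.

**New results.**

**Theorem 1.** Every graph $G$ with $n$ vertices and maximum degree $\Delta\ge2$ satisfies
$$\mathrm{ch}'(G)\le\Delta+O(\log^2\Delta+\log n).$$
In particular, $\mathrm{ch}'(G)\le\chi'(G)+O(\log^2 n)$.

This improves the Molloy–Reed bound whenever $\log n=o(\sqrt\Delta\log^4\Delta)$, and so whenever $\Delta\ge\log^2n$ and $n$ is large. For $\Delta\ge n^{\varepsilon}$, the error falls from a power of $\Delta$ to $O_\varepsilon(\log^2\Delta)$.

Theorem 1 follows from a statement that does not involve $n$. Let $\lambda=\{\lambda_1,\dots,\lambda_q\}$ be a partition of an integer. Following Zhu [16], a list assignment is a *$\lambda$-assignment* if the colours can be partitioned into $q$ groups so that every list has exactly $\lambda_i$ colours in the $i$th group.

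**Theorem 2.** There is an absolute constant $C$ with the following property. Let $\Delta\ge2$ and $s\ge C\log^2\Delta$ be integers. Let $G$ have maximum degree at most $\Delta$, and let $L$ assign a list of $\Delta+s$ colours to each edge.

- **(a)** All but at most $e^{-s/C}|E(G)|$ edges can be properly coloured from their lists.
- **(b)** If there are fewer than $e^{s/C}$ distinct lists, then $G$ is $L$-edge-colourable.
- **(c)** If $L$ is a $\lambda$-assignment and every part of $\lambda$ is at most $s/C$, then $G$ is $L$-edge-colourable.

There are fewer than $n^2$ lists, so (b) implies Theorem 1.

Zhu [16, Conjecture 2] conjectured that every $k$-edge-colourable graph can be edge-coloured from every $\lambda$-assignment, provided that $\lambda$ is a partition of $k$ with bounded parts and $k$ is large. He proved this for parts of size at most 2. Part (c) proves it for any bound on the parts, with $O(\log^2\Delta)$ additional colours.

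Let $\mathrm{ch}''$ denote the list total chromatic number. The standard inequality $\mathrm{ch}''\le\mathrm{ch}'+2$ shows that Theorem 1 also holds for $\mathrm{ch}''$. So the List Total Colouring Conjecture, recently disproved by Noel [14], fails by at most $O(\log^2n)$ for simple graphs. We also obtain an exact result, the list version of a theorem of Erdős and Wilson [4].

**Corollary 3.** For fixed $p\in(0,1)$, with probability tending to 1, the random graph $G=G(n,p)$ satisfies $\mathrm{ch}'(G)=\chi'(G)=\Delta(G)$.

These results do not settle the exact conjecture. Theorem 1 also gives no improvement when $\log n$ exceeds $\sqrt\Delta\log^4\Delta$.

**Method.** As in Zhu's treatment of line graphs, we split the colours into groups and use each group on its own subgraph. We use $O(\log\Delta)$ groups, and the subgraphs are bipartite. A naive random splitting loses about $\sqrt\Delta$ colours, because both list sizes and degrees fluctuate. We avoid these losses as follows.

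1. We never equalise the list sizes. Instead we maintain a condition of the form $\sum_{e\ni v}1/(|L(e)|-s)\le1$. Conditions of this kind appear in Kahn [10].
2. We show that a spread-out fractional matching can be moved onto a cut with relative error about $1/\Delta$ rather than $1/\sqrt\Delta$ (Lemma 6). The cut is found by repeatedly resampling a few vertices with a bias. Unlike the bipartite decompositions of pseudorandom graphs in [5], this needs no expansion.
3. We view the preference orders in Galvin's theorem as solutions of an integer program. We write down a fractional solution and round it with logarithmic error (Lemma 7).

## 2. Tools

In Sections 2–5, $\Delta$ is a sufficiently large integer and $\beta=\log\Delta$. Implied constants are absolute. For edge weights $w$, write $w(v)=\sum_{e\ni v}w_e$. A *fractional matching* is a nonnegative weighting with $w(v)\le1$ for all $v$.

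We use three standard inequalities. With a suitable implied constant, each of the following fails with probability at most $\Delta^{-10}$.

- **Hoeffding.** For a fixed vector $x$ and independent uniform signs $\sigma$, we have $|\langle x,\sigma\rangle|=O(\sqrt\beta\,\|x\|_2)$.
- **Hanson–Wright** (see [15]). For such signs and a fixed matrix $M$ with zero diagonal, $|\sigma^{\mathsf T}M\sigma|=O(\beta\|M\|_F)$, where $\|\cdot\|_F$ is the Frobenius norm.
- **Bernstein.** A sum of independent mean-zero variables, each bounded in absolute value by $m$ and with total variance at most $V$, is $O(\sqrt{\beta V}+\beta m)$.

We use the Lovász Local Lemma in the following form. Suppose that independent choices are made at the vertices of a graph of maximum degree at most $2\Delta$. Each vertex $v$ has at most $\Delta^3$ bad events. Each of these has probability at most $\Delta^{-10}$ and is determined by the choices within distance 2 of $v$. Then some outcome avoids all bad events, since each event is independent of all but $O(\Delta^7)$ others.

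**Lemma 4 (Galvin [6]).** Let $B$ be a bipartite graph with a linear order on the edges at each vertex. Suppose that the list size of each edge $uv$ exceeds the number of its predecessors at $u$ plus the number of its predecessors at $v$. Then $B$ can be edge-coloured from its lists.

*Proof.* Choose a colour $c$. By the Gale–Shapley theorem, the edges whose lists contain $c$ include a matching $M$ such that every other such edge is preceded, at one of its ends, by an edge of $M$. Colour $M$ with $c$, delete $M$, and remove $c$ from all lists. The hypothesis is preserved, so we can repeat until all edges are coloured. ∎

The next lemma is a local form of the iterated rounding arguments of Beck and Fiala [1], Karmarkar and Karp [11], and Bohus [2].

**Lemma 5.** Let a finite set $X$ be partitioned into *groups*, and let $x\in[0,1]^X$ have sum 1 on each group. Suppose we are given linearly ordered subsets of $X$, called *chains*, each of size at most $N$, with each element in at most two chains. Then there is $y\in\{0,1\}^X$ with sum 1 on each group such that every initial segment $P$ of every chain satisfies
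$$\Big|\sum_{i\in P}(y_i-x_i)\Big|\le9(1+\log_2N).$$

*Proof.* We modify $x$ gradually. Call a coordinate *floating* if it lies in $(0,1)$. Only floating coordinates will change.

Each chain passes through its own sequence of epochs. Suppose it has $F>0$ floating coordinates when an epoch starts. Split them, in order, into $\lfloor F/10\rfloor$ *blocks* of ten and a remainder of at most nine. The epoch ends once the chain has at most $F/2$ floating coordinates. A new epoch then starts, if any floating coordinates remain. Each chain has at most $1+\log_2N$ epochs.

Suppose there are currently $f>0$ floating coordinates. A group that contains one contains at least two, so there are at most $f/2$ such groups. The number of blocks of a chain is at most one fifth of its current number of floating coordinates, so there are at most $2f/5$ blocks in all. Since $f/2+2f/5<f$, some nonzero direction supported on the floating coordinates preserves all group sums and all block sums. Move in this direction until another coordinate becomes 0 or 1. Repeat until none is floating.

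Within one epoch, the coordinates of $P$ that can change consist of whole blocks and at most nine others. So the sum over $P$ changes by at most 9 per epoch. ∎

## 3. Moving a fractional matching onto a cut

In the application of the next lemma, the left side of (1) will measure the load left at $v$ after one group of colours has been used.

**Lemma 6.** There is an absolute constant $K$ with the following property. Let $H$ have maximum degree at most $\Delta$, let $K\beta\le D\le\Delta$, and let $p$ be a fractional matching of $H$ with all $p_e\le1/D$. Let $t$ and $t_e=t+\delta_e$ (for $e\in E(H)$) lie in $[0,\frac12]$, with all $|\delta_e|\le\eta$. Then there is a fractional matching $w\le\frac52p$ with bipartite support such that, for every vertex $v$,
$$\sum_{e\ni v}\big(p_e+t_e(p_e-w_e)\big)\le1+K\Big(\frac{\beta+\beta^2\eta}{D}+\sum_{e\ni v}p_e\delta_e^2\Big).\tag{1}$$

*Proof.* Take $\lceil D\rceil+1$ disjoint copies of $H$. Join the copies of each vertex $v$ by a clique whose edges have $p_e=(1-p(v))/\lceil D\rceil$ and $\delta_e=0$. Every term on the left of (1) is nonnegative, so the conclusion for this larger graph implies the conclusion for $H$. We may therefore assume that $p(v)=1$ for all $v$ and that the maximum degree is at most $2\Delta$.

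Let $A$ be the symmetric matrix with $A_{uv}=p_{uv}$ on edges and zero elsewhere. It has zero diagonal, row sums 1, and entries at most $1/D$. In particular, its rows have Euclidean norm at most $D^{-1/2}$.

Put $\varepsilon=\sqrt{\beta/D}$. No implied constant below depends on $K$, so we may assume that $\varepsilon$ is as small as needed. Products of vectors, and $O(\cdot)$ bounds on vectors, are taken coordinatewise.

Define $\rho_v=(\sum_{e\ni v}p_e\delta_e^2)^{1/2}$ and the vector $y_v=(A_{vu}\delta_{vu})_u$. Then
$$\|y_v\|_1\le\rho_v,\qquad\|y_v\|_2\le\rho_v/\sqrt D,\qquad\|y_v\|_\infty\le\eta/D.$$

**Step 1: a random cut.** Give the vertices independent uniform signs $\sigma^0$, and put $\xi^0=\sigma^0$. Define
$$z_v(x)=\sum_uA_{vu}\sigma^0_uA_{ux},\qquad m_{vx}=\sum_uA_{vu}^2A_{ux}^2.$$
We have $m_{vx}\le D^{-3}$ and $\sum_xm_{vx}\le D^{-2}$. Hoeffding's inequality gives the bounds
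$$(A\xi^0)_v=O(\varepsilon),\qquad\langle y_v,\xi^0\rangle=O(\varepsilon\rho_v),\qquad z_v(x)^2=O(\beta m_{vx}).$$
The quadratic form $\langle z_v,\xi^0\rangle=\sum_{u,x}A_{vu}A_{ux}\sigma^0_u\sigma^0_x$ has zero diagonal and Frobenius norm at most $1/D$. So Hanson–Wright gives
$$\langle z_v,\xi^0\rangle=O(\varepsilon^2).$$
The vector $z_v$ is supported within distance 2 of $v$. By the Local Lemma we can fix $\sigma^0$ so that all these bounds hold. In particular,
$$\|z_v\|_2=O(\sqrt\beta/D),\qquad\|z_v\|_\infty=O(\varepsilon/D).$$

**Step 2: correcting the cut.** Let $h_0=K_1\varepsilon\le1$, where the constant $K_1$ is chosen so that $\|A\xi^0\|_\infty\le h_0$. Put $h_j=2^{-j}h_0$. Let $J$ be the least index with $h_J\le K_2\varepsilon^2$, where $K_2$ is a large absolute constant. Then $J=O(\beta)$.

For $j=1,\dots,J$ we construct signs $\sigma^j$ and a vector $\xi^j$ such that
$$r^j:=A\xi^j\quad\text{satisfies}\quad\|r^j\|_\infty\le h_j.$$
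This already holds for $j=0$.

Suppose round $j-1$ has been fixed, and write $h=h_{j-1}>K_2\varepsilon^2$. Select each vertex independently with probability $h$. Give each selected vertex $u$ an independent new sign with mean $-r^{j-1}_u/h\in[-1,1]$, and keep the other signs. Call the result $\sigma^j$, and set
$$\xi^j=\sigma^j-\mathbb E\sigma^j=\sigma^j-(1-h)\sigma^{j-1}+r^{j-1}.\tag{2}$$
The coordinates of $\xi^j$ are independent and have mean zero. They are bounded by 2 in absolute value and have variance at most $4h$. By Bernstein's inequality and the Local Lemma, we can fix an outcome in which, for every $v$,
$$\begin{aligned}
|(A\xi^j)_v|&=O(\varepsilon\sqrt h+\varepsilon^2)\le h/2,\\
\sum_{u\text{ selected}}A_{vu}&\le h+O(\varepsilon\sqrt h+\varepsilon^2)\le2h,\\
\langle y_v,\xi^j\rangle&=O(\varepsilon\rho_v\sqrt h+\varepsilon^2\eta),\\
\langle z_v,\xi^j\rangle&=O(\varepsilon^2\sqrt h+\varepsilon^3)=O(\varepsilon^2\sqrt h).
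\end{aligned}$$
The first two lines use that $K_2$ is large. This completes round $j$.

**Step 3: properties of the final cut.** Put $\sigma=\sigma^J$ and $g=\sum_{j<J}r^j$, so that $g=O(\varepsilon)$. Summing (2) gives, for every $i\le J$,
$$\sigma^i=\sum_{j\le i}\xi^j-\sum_{j<i}(h_j\sigma^j+r^j)=\sum_{j\le i}\xi^j+O(\varepsilon).\tag{3}$$
Applying $A$ shows that $A\sigma^i=O(\varepsilon)$ for every $i$. Applying $A$ to the exact identity in (3), with $i=J$, now gives
$$A\sigma+Ag-g=r^J-\sum_{j<J}h_jA\sigma^j=O(\varepsilon^2).\tag{4}$$

The vertices that were ever selected have total weight $O(\varepsilon)$ in each row of $A$. Hence
$$(A(\sigma g))_v=(A(\sigma^0g))_v+O(\varepsilon^2)=\sum_{j<J}\langle z_v,\xi^j\rangle+O(\varepsilon^2)=O(\varepsilon^2).\tag{5}$$
Also, by (3),
$$\langle y_v,\sigma\rangle=\sum_{j\le J}\langle y_v,\xi^j\rangle+O(\varepsilon\rho_v)=O(\varepsilon\rho_v+\beta\varepsilon^2\eta).\tag{6}$$

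**Step 4: the weights.** Define
$$\tilde w_{uv}=A_{uv}(1-\sigma_u\sigma_v)(1+\sigma_ug_u+\sigma_vg_v).$$
This is supported on the cut given by $\sigma$, and $0\le\tilde w\le\frac52p$. Expanding the product and using (4) and (5), we get
$$\tilde w(v)=1-\sigma_v(A\sigma+Ag-g)_v+(A(\sigma g))_v-g_v(A\sigma)_v=1+O(\varepsilon^2).$$
Scale $\tilde w$ down by a factor $1-O(\varepsilon^2)$ to obtain a fractional matching $w$. Then $w(v)=1-O(\varepsilon^2)$ and $p_{uv}-w_{uv}=A_{uv}(\sigma_u\sigma_v+O(\varepsilon))$. By (6), the left side of (1) equals
$$1+t(1-w(v))+\sigma_v\langle y_v,\sigma\rangle+O(\varepsilon\rho_v)=1+O(\varepsilon^2+\varepsilon\rho_v+\beta\varepsilon^2\eta).$$
Since $\varepsilon\rho_v\le\varepsilon^2+\rho_v^2$, this proves (1). ∎

## 4. Using one group of colours

In the next lemma, $a_e$ is the number of colours that $e$ has in the current group. The number $b_e$ counts its colours in later groups, less a reserve. The lemma says that the current group can be used up at a cost of $\gamma_e$ from the reserve.

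**Lemma 7.** There is an absolute constant $K'$ with the following property. Let $H$ have maximum degree at most $\Delta$, and let $K'\beta\le k\le2\Delta$. Suppose that integers $a_e$ and reals $b_e$ satisfy
$$k/20\le a_e\le b_e/2\le k/2\tag{7}$$
for every edge $e$, and that $\sum_{e\ni v}1/(a_e+b_e)\le1$ for every vertex $v$. Fix $t\in[0,\frac12]$, and put
$$\delta_e=\frac{a_e}{b_e}-t,\qquad\eta=\max_e|\delta_e|,\qquad\gamma_e=K'(\beta+\beta^2\eta+k\delta_e^2).$$
Assume that $\gamma_e\le k$ for all $e$. Then there is a set $B\subseteq E(H)$ such that:

- **(i)** $B$ can be properly coloured from any lists of sizes $a_e$;
- **(ii)** $\displaystyle\sum_{e\ni v,\ e\notin B}\frac1{b_e+\gamma_e}\le1$ for every vertex $v$.

*Proof.* Apply Lemma 6 with $p_e=1/(a_e+b_e)$, $t_e=a_e/b_e$ and $D=k/7$. We obtain a fractional matching $w$ supported on a cut $(V^+,V^-)$. By (7), $a_ew_e\le\frac52a_ep_e\le\frac56$.

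Let $R=\lceil9(1+\log_2\Delta^2)\rceil=O(\beta)$ and $a'_e=a_e-2R$. For large $K'$, all $a'_e$ are positive.

**Variables.** Each edge $e$ has a variable $(e,*)$, which represents leaving $e$ uncoloured. Its value is
$$x_{e,*}=1-a'_ew_e\ge\tfrac16.$$
If $w_e>0$, then $e$ also has variables $(e,i)$ for $1\le i\le a'_e$, each of value $w_e$. The variable $(e,i)$ has *position* $i$ at the end of $e$ in $V^+$, and position $a'_e+1-i$ at the end in $V^-$. The variables of each edge form a group, and their values sum to 1.

**Chains.** Each vertex $v$ has two chains.

- The first consists of the variables $(e,i)$ with $e\ni v$, in nondecreasing order of position at $v$.
- The second consists of the variables $(e,*)$ with $e\ni v$, in nonincreasing order of $1/(b_e+\gamma_e)$.

Every variable lies in two chains, and every chain has size at most $\Delta^2$. Lemma 5 therefore chooses one variable for each edge, with error at most $R$ on every initial segment. Let $B$ be the set of edges whose chosen variable is not $(e,*)$. These edges form a bipartite graph.

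**Proof of (i).** The variables with position at most $r$ at $v$ have total value at most $r\,w(v)\le r$. So at most $r+R$ of them are chosen. Order the edges of $B$ at each vertex according to the first chain. If $(e,i)$ is chosen, then the total number of predecessors of $e$ at its two ends is at most
$$(i+R-1)+(a'_e+1-i+R-1)=a_e-1.$$
Lemma 4 gives (i).

**Proof of (ii).** If $p(v)\le\frac23$, then (ii) holds because $1/b_e\le\frac32p_e$. So assume $p(v)>\frac23$. All sums below are over edges at $v$.

Since $b_e\ge k/10$, summation by parts along the second chain gives
$$\sum_{e\notin B}\frac1{b_e+\gamma_e}\le\sum_e\frac{x_{e,*}}{b_e+\gamma_e}+\frac{10R}k.$$
Using $x_{e,*}\ge\frac16$, $1/b_e\ge p_e$ and $b_e+\gamma_e\le2k$, we have
$$\frac{x_{e,*}}{b_e+\gamma_e}=\frac{x_{e,*}}{b_e}-\frac{x_{e,*}\gamma_e}{b_e(b_e+\gamma_e)}\le\frac{1-a_ew_e}{b_e}+\frac{20Rw_e}k-\frac{p_e\gamma_e}{12k}.$$
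Moreover, $(1-a_ew_e)/b_e=p_e+t_e(p_e-w_e)$. So (1) yields
$$\sum_{e\notin B}\frac1{b_e+\gamma_e}\le1+\frac{7K(\beta+\beta^2\eta)+30R}k+K\sum_ep_e\delta_e^2-\frac1{12k}\sum_ep_e\gamma_e.$$
Since $p(v)>\frac23$ and $R=O(\beta)$, the right side is at most 1 when $K'$ is large. ∎

## 5. The iteration

For an integer $s$ with $1\le s\le\Delta$, put $k_j=0.9^j(\Delta+s)$. Let $T$ be the least index with $k_T<1.5s$. Then $T=O(\beta)$ and $k_T\ge1.35s$.

**Proposition 8.** There is an absolute constant $\kappa\in(0,1)$ with the following property. Suppose that $Q:=\kappa s\ge\beta^2$. Let $G$ have maximum degree at most $\Delta$ and edge lists $L(e)$ of size $\Delta+s$. Let $U_0\supseteq U_1\supseteq\dots\supseteq U_T$ be sets of colours, with $U_0$ containing all colours, and put $\ell_j(e)=|L(e)\cap U_j|$. If every edge satisfies
$$\sum_{j=0}^T\frac{(\ell_j(e)-k_j)^2}{k_j}\le Q,\tag{8}$$
then $G$ is $L$-edge-colourable.

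*Proof.* We will fix an absolute constant $M$, and then take $\kappa$ sufficiently small, with $M^2\kappa\le1$. The implied constants below depend on neither $M$ nor $\kappa$. Put $d_j(e)=|\ell_j(e)-k_j|$. For $j\le T$ we have $Q\le\kappa k_j$, and hence
$$d_j(e)\le\sqrt{Qk_j},\qquad MQ\le\sqrt{Qk_j}\le\sqrt\kappa\,k_j.\tag{9}$$

We construct graphs $G=H_0\supseteq H_1\supseteq\dots\supseteq H_T$ and numbers $\Gamma_j(e)\in[0,MQ]$ for $e\in H_j$. The edges outside $H_j$ will be properly coloured from their lists using colours outside $U_j$, and we will have
$$\sum_{e\ni v,\ e\in H_j}\frac1{\ell_j(e)-s+\Gamma_j(e)}\le1\quad\text{for every }v.\tag{10}$$
The denominators are positive, by (9) and $k_j\ge1.35s$. Start with $\Gamma_0=0$. Then (10) holds because $\ell_0(e)-s=\Delta$.

Let $j<T$. We apply Lemma 7 to $H_j$ with
$$k=k_j,\quad a_e=\ell_j(e)-\ell_{j+1}(e),\quad b_e=\ell_{j+1}(e)-s+\Gamma_j(e),\quad t=\frac{0.1k_j}{0.9k_j-s}.$$
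For small $\kappa$ we have $K'\beta\le k\le2\Delta$. Since $s\le\frac23k_j$, we have $0.9k_j-s\ge\frac7{30}k_j$, and so $t\le\frac37$.

The numbers $a_e$ and $b_e$ differ from $0.1k_j$ and $0.9k_j-s$, respectively, by at most
$$d_j(e)+d_{j+1}(e)+MQ\le3\sqrt{Qk_j}\le3\sqrt\kappa\,k_j.$$
So (7) holds for small $\kappa$, and
$$\delta_e=O\Big(\frac{d_j(e)+d_{j+1}(e)+MQ}{k_j}\Big),\qquad\eta=O\big(\sqrt{Q/k_j}\big).$$
The cost in step $j$ therefore satisfies
$$\gamma_e=O\Big(\beta+\beta^2\sqrt{\frac Q{k_j}}+\frac{d_j(e)^2}{k_j}+\frac{d_{j+1}(e)^2}{k_{j+1}}+\frac{M^2Q^2}{k_j}\Big).\tag{11}$$
The $k_j$ form a geometric sequence with $k_T\ge s$. Together with (8), this shows that the sum of the right side of (11) over all $j<T$ is
$$O(T\beta+\beta^2+Q+M^2\kappa Q)=O(Q).$$
Fix $M$ to be the implied constant in this last bound. Then $\gamma_e\le MQ\le k_j$, so Lemma 7 applies.

Colour the resulting set $B$ with the colours in $U_j\setminus U_{j+1}$. Put $H_{j+1}=H_j-B$ and $\Gamma_{j+1}(e)=\Gamma_j(e)+\gamma_e$. By the choice of $M$ we have $\Gamma_{j+1}(e)\le MQ$. Lemma 7(ii) is exactly (10) for $j+1$.

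Finally, $s>\frac23k_T$. By (9), for small $\kappa$, every denominator in (10) with $j=T$ is at most $0.4k_T$. So $H_T$ has maximum degree at most $0.4k_T$. Each of its edges has at least $0.9k_T$ colours in $U_T$, and no colour of $U_T$ has been used. We finish by colouring $H_T$ greedily. ∎

## 6. Proofs of the main results

**Proof of Theorem 2.** If $s\ge\Delta$, greedy colouring succeeds. By taking $C$ large, we may therefore assume that $s<\Delta$, that $\Delta$ is sufficiently large, and that $Q=\kappa s\ge\beta^2$.

*Parts (a) and (b).* Give each colour $c$ an independent uniform value $\omega_c\in[0,1]$, and put $U_j=\{c:\omega_c\le0.9^j\}$. Fix a list, and consider the vector
$$X=\big((\ell_j-k_j)/\sqrt{k_j}\big)_{j=0}^T.$$
Condition (8) says that $\|X\|_2^2\le Q$.

For a unit vector $y\in\mathbb R^{T+1}$, the variable $\langle X,y\rangle$ is a sum of $k_0$ independent copies of $Y-\mathbb EY$, where
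$$Y=\sum_jy_jk_j^{-1/2}\,\mathbf 1[\omega\le0.9^j]$$
and $\omega$ is uniform in $[0,1]$. We have
$$|Y|\le\Big(\sum_j\frac1{k_j}\Big)^{1/2}=O(s^{-1/2}),\qquad k_0\,\mathbb EY^2=\sum_{i,j}y_iy_j\,0.9^{|i-j|/2}=O(1).$$
Since $Q\le s$, Bernstein's inequality gives
$$\Pr\big(|\langle X,y\rangle|>\tfrac12\sqrt Q\big)\le2e^{-c_0Q}$$
for an absolute constant $c_0>0$.

The unit sphere of $\mathbb R^{T+1}$ has a $\frac12$-net of size at most $5^{T+1}$, and $\|X\|_2$ is at most twice the maximum of $\langle X,y\rangle$ over this net. So, for large $C$, the list violates (8) with probability at most
$$2\cdot5^{T+1}e^{-c_0\kappa s}\le e^{-s/C}.$$

Hence, for some choice of the sets $U_j$, at most $e^{-s/C}|E(G)|$ edges violate (8). Applying Proposition 8 to the other edges proves (a). If there are fewer than $e^{s/C}$ distinct lists, then for some choice no list violates (8). This proves (b).

*Part (c).* Order the colour groups of the $\lambda$-assignment. Let $U_j$ be the union of the longest initial segment of groups whose parts sum to at most $k_j$. Then $|\ell_j(e)-k_j|\le s/C$ for every edge $e$. The left side of (8) is at most
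$$\frac{s^2}{C^2}\cdot\frac{10}{k_T}\le\frac{10s}{C^2}\le Q,$$
so Proposition 8 applies. ∎

**Proof of Corollary 3.** With probability tending to 1, the largest degree $\Delta$ of $G(n,p)$ exceeds the second largest by at least $n^{1/3}$ (Bollobás [3, Theorem 3.15]). Let $v$ be the vertex of degree $\Delta$, and take any lists of size $\Delta$.

Colour the edges at $v$ greedily. Each remaining edge loses at most two colours. By Theorem 1, for large $n$,
$$\mathrm{ch}'(G-v)\le\Delta-n^{1/3}+O(\log^2n)\le\Delta-2.$$
So the colouring extends to $G$, and $\Delta\le\chi'(G)\le\mathrm{ch}'(G)\le\Delta$. ∎

The gap between the two largest degrees is typically of order $\sqrt{n/\log n}$. This argument therefore needs an error term below $\sqrt\Delta$, which the earlier bounds do not provide.
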